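\documentclass[10pt]{article}
\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm,fullpage}
\newcommand{\E}{\mathbb E}
\newcommand{\Pp}{\mathbb P}
\newcommand{\T}{\mathbb T}
\newcommand{\1}{\mathbf 1}
\newcommand{\cC}{\mathcal C}
\newcommand{\cP}{\mathcal P}
\newcommand{\cG}{\mathcal G}
\newcommand{\cE}{\mathcal E}
\newcommand{\cyc}{\operatorname{cyc}}
\newcommand{\PD}{\mathrm{PD}}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem*{mainresult}{Main result}

\title{Critical point and Poisson--Dirichlet law for the cycle-weighted\\ interchange process on Hamming graphs}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\maketitle

\begin{abstract}
We consider the interchange process weighted by $\theta^{\#\text{cycles}}$ on the Hamming graph $H(2,n)$. For every $\theta>0$ we show that macroscopic cycles appear exactly at the critical point of the mean-field random-cluster model. Above that point their normalized lengths converge to an explicit multiple of the Poisson--Dirichlet distribution $\PD(\theta)$. This settles two problems of Adamczak, Kotowski and Miłoś, and it includes the quantum Heisenberg ferromagnet. The result holds on all regular expanders of diverging degree. For $\theta=1$ it holds on all Hamming graphs, in particular on the hypercube.

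The main tool is a gluing inequality for the cyclic random walk. It shows that long cycles are spread evenly over the graph and over each other.
\end{abstract}

\tableofcontents

\section{Introduction}

In the interchange process, transpositions arrive along the edges of a graph according to Poisson clocks. Weighting the resulting permutation by $\theta^{\#\text{cycles}}$ gives a family of models whose member $\theta=2$ represents the quantum Heisenberg ferromagnet \cite{Toth}. For $\theta=1$ on the complete graph, Schramm \cite{Sch} proved that macroscopic cycles emerge at the percolation threshold and obey the law $\PD(1)$.

Adamczak, Kotowski and Miłoś \cite{AKM} studied the Hamming graph $H(2,n)=K_n\times K_n$ with rate $\beta/(n-1)$ per edge. Writing $\Theta=\max(\theta,1/\theta)$, they proved that macroscopic cycles exist for $\beta>\Theta/2$ and do not exist for $\beta<1/(2\Theta)$. They asked for the critical value, conjectured that it equals $1$ when $\theta=2$, and conjectured a $\PD(\theta)$ limit. Informally, we prove the following.

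\begin{mainresult}
For every $\theta>0$, the critical value on $H(2,n)$ is $\theta/2$ if $\theta\le2$, and $\frac{\theta-1}{\theta-2}\log(\theta-1)$ if $\theta>2$. Below it all cycles have length $o(n^2)$. Above it the macroscopic cycles cover an explicit fraction of the graph, which they divide according to $\PD(\theta)$.
\end{mainresult}

We turn to precise statements. Let $G=(V,E)$ be a simple $d$-regular graph on $N$ vertices, and let $P$ be its adjacency matrix divided by $d$. Put $\T=\mathbb R/\mathbb Z$ and fix $\lambda,\theta>0$. A \emph{configuration} $\omega$ is a finite subset of $E\times\T$. Composing its transpositions in the order of their times in $[0,1)$ gives a permutation $\sigma$ of $V$. Let $\ell(\omega)$ be the number of cycles of $\sigma$, and let $c_1\ge c_2\ge\dots$ be their lengths, padded with zeros. Let $\mathcal B$ be the Poisson law with intensity $\lambda/d$ on each edge. The \emph{cycle-weighted interchange process} is the probability measure
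\[
\mu(d\omega)\propto\theta^{\ell(\omega)}\,\mathcal B(d\omega).
\]
The Hamming graph $H(r,n)$ has vertex set $\mathbb Z_n^r$, and two vertices are adjacent if they differ in exactly one coordinate. On $H(2,n)$ we have $\lambda=2\beta$.

Define
\[
\lambda_c=\begin{cases}\theta,&\theta\le2,\\ 2\frac{\theta-1}{\theta-2}\log(\theta-1),&\theta>2,\end{cases}
\qquad\qquad F_\lambda(s)=\frac{e^{\lambda s}-1}{e^{\lambda s}+\theta-1}.
\]
For $\lambda>\lambda_c$ let $m=m(\lambda)>0$ be the largest solution of $s=F_\lambda(s)$, and otherwise let $m=0$. \emph{Throughout, we exclude the value $\lambda=\lambda_c$ when $\theta>2$.} All limits are taken along a sequence of graphs with $d\to\infty$.

\begin{theorem}\label{thm:main}
Suppose that the second largest eigenvalue of $P$ is at most $1-g$, for a fixed $g>0$. Then, for all $\theta$ and $\lambda$,
\begin{equation}\label{eq:PD}
(c_1/N,\,c_2/N,\dots)\ \Longrightarrow\ m\cdot\PD(\theta)
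\end{equation}
in the sense of finite-dimensional distributions.
\end{theorem}

This covers $K_n$, $H(2,n)$ and $H(r,n)$ for every fixed $r$, with $g=1/r$. For the unweighted process the dimension may grow.

\begin{theorem}\label{thm:cube}
If $\theta=1$, then \eqref{eq:PD} holds for all $\lambda$ along every sequence of Hamming graphs $H(r,n)$ with $n^r\to\infty$.
\end{theorem}

The density of long cycles can be found without any geometric assumption.

\begin{theorem}\label{thm:density}
For all $\theta$ and $\lambda$, and every sequence of regular graphs with $d\to\infty$,
\[
\lim_{K\to\infty}\limsup_{N\to\infty}\ \E\Big|\frac1N\sum_{i:\,c_i\ge K}c_i-m\Big|=0.
\]
\end{theorem}

Hence, in the setting of the first two theorems, cycles of intermediate length carry no mass. The bounds of \cite{AKM} hold for a general Lipschitz function in place of $\ell$. In that generality they cannot be improved, as the weight $\theta^{|\omega|}$ shows.

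\paragraph{Interchange process.} On the hypercube $\{0,1\}^r$ with rate $\lambda/r$ per edge, macroscopic cycles exist exactly when $\lambda>1$. Their total mass solves $1-m=e^{-\lambda m}$.

\paragraph{Quantum Heisenberg model.} For $\theta=2$ on $H(2,n)$ we have $m=\tanh(\beta m)$. In Tóth's representation the correlation $\langle S^3_xS^3_y\rangle$ is one quarter of the probability that $x$ and $y$ share a cycle. Therefore $\langle(N^{-1}\sum_xS_x^3)^2\rangle\to m^2/12$, and there is long-range order exactly when $\beta>1$.

\paragraph{Outline of proof strategy.} When the degree is large, almost every short cycle is a whole tree component of the graph formed by $\omega$. On the exponential scale the model is therefore a random-cluster model. Section \ref{sec:density} uses this to compute $m$.

Section \ref{sec:equi} contains the central argument. Average a test function over the past and over the future of the cyclic random walk. At most scales the two averages nearly agree, by the parallelogram law. Inserting a transposition glues the past of one point to the future of a neighboring point, at a bounded cost in probability. So neighboring points have nearly equal averages, and expansion makes these averages constant.

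In Section \ref{sec:macro} the same inequality shows that the transpositions already present are also spread evenly among long cycles. Balancing insertions against deletions then excludes cycles of intermediate length and yields the Ewens sampling formula.

\paragraph{Related works.}
\begin{itemize}
\item The closest work is \cite{AKM}, which builds on \cite{MS}. Our tolerant measures are modeled on its admissible weights. Macroscopic cycles on $H(2,n)$ for large $\beta$ were also obtained in \cite{AK}.
\item On the complete graph, Björnberg found large cycles for $\lambda>\theta>1$ \cite{Bj1} and the critical point for integer $\theta$ \cite{Bj2}. Björnberg, Fröhlich and Ueltschi \cite{BFU} showed, for integer $\theta$, that certain generating functions agree with those of $\PD(\theta)$. The split--merge heuristic for this law is described in \cite{GUW}. To our knowledge, \eqref{eq:PD} is new for $\theta\neq1$ even on $K_n$.
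\item On the hypercube, cycles of length $N^{1/2-\varepsilon}$ were found in \cite{KMU}, and macroscopic cycles for $\lambda$ of order $r$ in \cite{HS}.
\item For sparse random graphs see \cite{Pou,Kli}. On $\mathbb Z^D$ at low temperature, infinite cycles for $\theta=1$ and $D\ge5$ are due to Elboim and Sly \cite{ES}, and the preprint \cite{OAI} treats spontaneous magnetization for $D\geq3$. These works concern bounded degrees and do not locate the critical point.
\item The quantities $\lambda_c$ and $m$ come from Bollobás, Grimmett and Janson \cite{BGJ}. In Section \ref{sec:density} we borrow their coloring of clusters, the reduction to an Ising model from \cite{BBC}, mean-field arguments in the style of \cite{BM,Cha}, and the trifurcation count of \cite{BK}. The gluing argument is related in spirit to the indistinguishability theorem of Lyons and Schramm \cite{LS}.
\end{itemize}

\paragraph{Further research and open questions.} We do not treat the discontinuity point $\lambda=\lambda_c$ for $\theta>2$. On the hypercube with $\theta\ne1$ we obtain Theorem \ref{thm:density}, but not \eqref{eq:PD}. Below $\lambda_c$ we prove $c_1=o(N)$; we do not extend the bound $c_1=O(\log N)$, proved in \cite{AKM} for $\lambda<1/\Theta$, to the whole subcritical phase.

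\section{The cyclic random walk -- preliminaries}

Let $\Omega=V\times\T$. An element $(\{x,y\},t)$ of $\omega$ is a \emph{bridge} with \emph{ends} $(x,t)$ and $(y,t)$. The \emph{cyclic random walk} moves along $\{x\}\times\T$ at unit speed and jumps across every bridge it meets. We take it right-continuous. It is a measure-preserving flow on $\Omega$, whose orbits we call \emph{loops}. Loops correspond to the cycles of $\sigma$ and have the same lengths. An \emph{arc} is a half-open segment of a loop, or a whole loop. The \emph{strand} of $x\in V$ is the arc of length one starting at $(x,0)$, and $j(x)$ is the number of jumps on it.

The bridges form a multigraph on $V$, with degrees $\deg(x)$. Its components are called \emph{clusters}. Let $\Lambda_K\subset\Omega$ be the union of the loops of length at least $K$. Let $S_K\subset V$ be the union of the clusters with at least $K$ vertices.

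For $A\subset V$ or $A\subset\Omega$, the symbol $|A|$ denotes normalized measure; cardinality is written $\#$. Inner products and norms are normalized too. The slice of $A\subset\Omega$ at time $t$ is $A_t$, and $P$ acts on each slice. If $A$ is a finite union of arcs, $\partial A$ is the set of points where $\1_A$ changes along the walk. At most $\#\partial A$ strands meet both $A$ and its complement, and $\big||A_t|-|A|\big|\le\#\partial A/N$.

Let $\vec\omega$ be the set of ordered pairs of ends of bridges, and put
\[
W(A,B)=\tfrac1N\#\{(\xi,\eta)\in\vec\omega:\ \xi\in A,\ \eta\in B\}=W(B,A).
\]
Summing $j$ over the strands that meet $A$ gives
\begin{equation}\label{eq:UI}
W(A,\Omega)\le\|j\|_2\,\big(|A|+2\#\partial A/N\big)^{1/2}.
\end{equation}

A \emph{random adjacent pair} $(\xi,\eta)$ is $((x,t),(y,t))$, where $(x,y)$ is a uniform oriented edge and $t$ is uniform, independently of everything else. We write $\omega+\xi\eta$ for $\omega$ with this bridge inserted. Insertion either merges two loops or splits one. A pair is \emph{$L$-free} if the walk started at $\xi$ or $\eta$ does not visit $\{\xi,\eta\}$ during the time interval $(0,L)$. This property is unaffected by inserting the bridge $\xi\eta$. Since a loop meets a slice once per unit time,
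\begin{equation}\label{eq:free}
\Pp\big(\xi,\eta\in\Lambda_L,\ (\xi,\eta)\text{ is not $L$-free}\big)\le2L/d.
\end{equation}

A probability measure proportional to $e^{U(\omega)}\mathcal B(d\omega)$ is \emph{tolerant} if inserting a bridge changes $U$ by at most $|\log\theta|+1$. The measure $\mu$ is tolerant, and expectations refer to it unless stated otherwise. For a tolerant measure and $f\geq0$, the Mecke formula \cite{LP} reads
\begin{equation}\label{eq:mecke}
\E\,\frac1N\sum_{(\xi,\eta)\in\vec\omega}f(\xi,\eta,\omega)=\lambda\,\E\big[e^{U(\omega+\xi\eta)-U(\omega)}f(\xi,\eta,\omega+\xi\eta)\big].
\end{equation}
Constants $C,c>0$ depend only on $\theta,\lambda,g$. For random quantities, $o(1)$ and $\to$ refer to convergence in probability. The next two lemmas are proved in Appendix \ref{app}.

\begin{lemma}\label{lem:basic}
The following hold uniformly over tolerant measures.
\begin{enumerate}
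\item[(a)] Every moment of $\deg(x)$ and of $j(x)$ is bounded.
\item[(b)] Fix $K$. Let $B_K$ be the union of those loops shorter than $K$ that are not of the form $D\times\T$, with $D$ a cluster which is a tree. Then $\E|B_K|\to0$.
\end{enumerate}
\end{lemma}

Let $\kappa(\omega)$ be the number of clusters, and $t_K(\omega)$ the number of tree clusters with fewer than $K$ vertices. Then
\begin{equation}\label{eq:loopcluster}
t_K\le\kappa\le\ell\le t_K+N/K+N|B_K|,\qquad 0\le|S_K|-|\Lambda_K|\le|B_K|.
\end{equation}
In particular $\E(\ell-\kappa)=o(N)$, uniformly over tolerant measures.

A deterministic family $\cC$ of functions $V\to[-1,1]$ is \emph{small} if $\log\#\cC=o(N)$.

\begin{lemma}\label{lem:net}
There is a small family $\cP$, containing the constant $1$, such that every $Pf$ with $f\colon V\to[-1,1]$ lies within $L^2$-distance $o(1)$ of $\cP$, uniformly in $f$.
\end{lemma}

Finally, let $H$ and $H_\phi$, $\phi\in\cC$, be bounded functions of $\omega$. Write $\E^{\varepsilon H}$ for expectation under the law tilted by $e^{\varepsilon H}$. Convexity gives, for $\varepsilon>0$,
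\begin{equation}\label{eq:tilt}
\log\E e^{\varepsilon H}\le\varepsilon\,\E^{\varepsilon H}H,\qquad
\E\max_{\phi\in\cC}H_\phi\le\frac1\varepsilon\Big(\log\#\cC+\max_{\phi\in\cC}\log\E e^{\varepsilon H_\phi}\Big).
\end{equation}

\section{Density of long cycles}\label{sec:density}

In this section $G$ is any regular graph with $d\to\infty$.

\begin{proposition}\label{prop:density}
For every small family $\cC$,
\[
\lim_{K\to\infty}\limsup_{N\to\infty}\ \E\max_{\phi\in\cC}|\ip{\1_{S_K}-m}{\phi}|=0.
\]
\end{proposition}

Taking $\cC=\{1\}$ and using \eqref{eq:loopcluster} proves Theorem \ref{thm:density}. In proving the proposition we may assume $\cC=-\cC$.

\subsection{The case $\theta\le2$}

Here $F_\lambda$ is increasing and strictly concave on $[0,1]$, with $F_\lambda(0)=0$, $F_\lambda'(0)=\lambda/\theta$ and $F_\lambda(1)<1$. Thus its iterates converge to $m(\lambda)$ from every positive starting point, and $m$ is continuous in $\lambda$.

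Fix $K$ and $h,\alpha\in(0,1)$. Choose a deterministic set $M\subset V$ with $|M|\le2h$ and $P\1_M\ge h/2$ everywhere. To obtain one, include each vertex with probability $h$, and then add the neighborhoods of the vertices at which the second condition fails. Let $\kappa_M$ be the number of clusters that miss $M$. For $\phi\in\cC$ put
\[
H=N\ip{\1_{S_K}-m}{\phi},\qquad\varepsilon=\alpha/(2K),\qquad\mu_*(d\omega)\propto\theta^{\kappa_M}e^{\varepsilon H}\mathcal B(d\omega).
\]
An insertion changes $\varepsilon H$ by at most $\alpha$, so $\mu_*$ is tolerant. In Steps 1--3 we work under $\mu_*$, and all estimates are uniform in $\phi$. Let $T$ be the union of the clusters that meet $M$, and let $D(z)$ be the cluster of $z$.

\emph{Step 1: clusters that miss $M$.} If $z\notin T$, insert a bridge from $D(z)$ to $M$. Afterwards this is the bridge by which every path from $z$ first enters $M$, and at most one bridge has that property. So \eqref{eq:mecke} gives
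\begin{equation}\label{eq:susc}
\frac1N\sum_z\E\big[\#D(z)\,\1_{z\notin T}\big]\le C/h.
\end{equation}

Call $x$ a trifurcation if it is incident to three cut-edges of the multigraph, each separating at least $K$ vertices from $x$. Root a spanning tree in each cluster. The vertices with at least $K$ descendants form a forest with at most $N/K$ leaves, and every trifurcation is a branch point of this forest. So there are at most $N/K$ trifurcations.

Take a uniform vertex $x$ and three independent uniform neighbors. By Jensen's inequality all three lie in $S_K\setminus T$ with probability at least $(\E|S_K\setminus T|)^3$. By \eqref{eq:susc}, up to probability $O(1/(hd))$, the four vertices then lie in distinct clusters. Joining $x$ to the three neighbors makes it a trifurcation. Three applications of \eqref{eq:mecke}, followed by Cauchy--Schwarz, give
\begin{equation}\label{eq:BK}
(\E|S_K\setminus T|)^3\le C\,\E\big[\deg(x)^3\1_{x\text{ is a trifurcation}}\big]+o(1)\le CK^{-1/2}+o(1).
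\end{equation}

\emph{Step 2: one vertex.} Let $y\notin M$, and let $T^y$ be the set $T$ computed after deleting all bridges at $y$. Put $s^y=P\1_{T^y}(y)$. Condition on all bridges except those from $y$ to $T^y$, and let $i$ be the number of the latter. Then $y\in T$ exactly when $i\geq1$. Relative to $i=0$, a value $i\ge1$ has weight $\theta^{-1}(\lambda s^y)^i/i!$, up to a factor between $e^{-\alpha i}$ and $e^{\alpha i}$. With $F_\pm=F_{\lambda e^{\pm\alpha}}$, it follows that
\begin{equation}\label{eq:cavity}
F_-(s^y)\le\Pp(y\in T\mid\text{bridges not at }y)\le F_+(s^y).
\end{equation}
The set $T\setminus T^y$ is contained in the cluster that $y$ would have if $i$ were $0$, and $i=0$ has conditional probability at least $c$. So \eqref{eq:susc} gives
\begin{equation}\label{eq:stable}
\frac1N\sum_{y\notin M}\E\|P\1_T-P\1_{T^y}\|_\infty\le\frac{C}{hd}\to0.
\end{equation}

\emph{Step 3: the mean-field equation.} Put $s=P\1_T$ and $Y=\1_T-F_-(s)$. Let $f$ be the negative part of $PY=s-PF_-(s)$. Then
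\[
-\E\|f\|_2^2=\E\ip{f}{PY}=\frac1N\sum_y\E[Pf(y)\,Y(y)].
\]
The terms with $y\in M$ are nonnegative. In the other terms, \eqref{eq:stable} allows us to compute $f$ and $s$ from $T^y$, at a total cost $o(1)$. They are then nonnegative by \eqref{eq:cavity}. Hence $s\ge PF_-(s)$ up to an error $o(1)$ in $L^1$. The same argument, applied to the positive part of $P(\1_T-\1_M-F_+(s))$, gives $s\le P\1_M+PF_+(s)$ up to such an error.

Start from $h/2\le s\le1$ and iterate these inequalities a fixed, large number of times. We obtain
\[
\limsup_{h\to0}\limsup_{N\to\infty}\E\|s-m\|_1\le m(\lambda e^\alpha)-m(\lambda e^{-\alpha}).
\]
By \eqref{eq:cavity} and \eqref{eq:stable}, the average of $|\Pp(y\in T)-m|$ over $y$ is therefore negligible. Here this means that it tends to zero as $N\to\infty$, then $h\to0$, then $\alpha\to0$. Since $|T\setminus S_K|\le2hK$, the bound \eqref{eq:BK} shows that $\E_{\mu_*}H/N\le CK^{-1/6}$ up to a negligible term.

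\emph{Step 4: return to $\mu$.} Interpolate linearly between $\ell$ and $\kappa_M$ in the exponent of $\theta$, with or without the factor $e^{\varepsilon H}$. Every intermediate measure is tolerant. Under each of them, $0\le\E(\ell-\kappa_M)\le2hN+o(N)$. So the logarithm of the partition function changes by at most $ChN+o(N)$. By the first inequality in \eqref{eq:tilt}, applied to the weight $\theta^{\kappa_M}$,
\[
\log\E_\mu e^{\varepsilon H}\le\varepsilon\,\E_{\mu_*}H+ChN+o(N).
\]
Apply the second inequality in \eqref{eq:tilt}, and let $N\to\infty$, $h\to0$, $\alpha\to0$ in this order. The upper limit in Proposition \ref{prop:density} is then at most $CK^{-1/6}$. \qed

\subsection{The case $\theta>2$}

For $R\subset V$ define $Q(R)$ by
\[
\tfrac1N\log Q(R)=|R^c|\log(\theta-1)+\tfrac\lambda2\ip{\1_R}{P\1_R}+\tfrac{\lambda}{2(\theta-1)}\ip{\1_{R^c}}{P\1_{R^c}}.
\]
Put $\mathcal B'=e^{\lambda N/2}\mathcal B$. Then $Q(R)$ is the $\mathcal B'$-integral of $(\theta-1)^{\#R^c-\#\{\text{bridges in }R^c\}}$ over the configurations with no bridge between $R$ and $R^c$.

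Expand $\theta^\kappa$ by giving each cluster weight $1$ (red) or $\theta-1$ (white). The number of white clusters is at least the number of white vertices minus the number of white bridges. Since $\theta-1>1$, we get $Z:=\int\theta^\ell d\mathcal B'\ge\sum_RQ(R)$. Jensen's inequality for a Bernoulli set $R$ now gives $\log Z\ge N\max\Psi$, where
\[
\Psi(p)=-p\log p-(1-p)\log(1-p)+(1-p)\log(\theta-1)+\frac\lambda2\Big(p^2+\frac{(1-p)^2}{\theta-1}\Big).
\]
In the variable $2p-1$ this is the Curie--Weiss functional with external field
\[
\frac{\lambda(\theta-2)}{4(\theta-1)}-\frac12\log(\theta-1),
\]
which has the sign of $\lambda-\lambda_c$. So $\Psi$ has a unique maximizer $p_*$, namely the unique critical point at which $2p-1$ has the sign of the field. The substitution $p=(1+(\theta-1)s)/\theta$ turns $\Psi'(p)=0$ into $s=F_\lambda(s)$. Hence $p_*=(1+(\theta-1)m)/\theta$.

Fix $\delta>0$, and call $R$ bad if $\ip{\1_R-p_*}{\phi}\ge\delta$ for some $\phi\in\cC$. We claim that, for some $c(\delta)>0$,
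\begin{equation}\label{eq:bad}
\sum_{R\text{ bad}}Q(R)\le Z\,e^{-c(\delta)N+o(N)}.
\end{equation}
Divide the bad sets into $e^{o(N)}$ classes, according to a witness $\phi$ and an element of $\cP$ close to $P\1_R$. Within one class choose $R$ with probability proportional to $Q(R)$, and let $p(x)=\Pp(x\in R)$. Then $\|P\1_R-Pp\|_2=o(1)$ uniformly on the class, so
\[
\E\ip{\1_R}{P\1_R}=\ip p{Pp}+o(1)\le\ip pp+o(1),
\]
and likewise for $R^c$. The logarithm of the sum of $Q$ over the class is the entropy of $R$ plus $\E\log Q(R)$. By subadditivity of entropy it is at most $N\ip1{\Psi(p)}+o(N)$. Since $\|p-p_*\|_1\ge\delta$, this proves \eqref{eq:bad}.

Now sample $\omega$ from $\mu$. Color each tree cluster with fewer than $K$ vertices white with probability $1-1/\theta$, independently. Let $R$ be the set of all vertices that are not white. By \eqref{eq:loopcluster}, the event $\ell-t_K\le2N/K$ has probability tending to one. The probability that this event occurs and that $R$ takes a given value is at most $\theta^{2N/K}Q(R)/Z$. So for $K$ large, $R$ is bad with probability $o(1)$.

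Given $\omega$, choose $\phi\in\cC$ maximizing $\ip{\1_{S_K}-m}\phi$. The conditional variance of $\ip{\1_R-p_*}\phi$ is at most $K/N$. Its conditional mean is $(1-1/\theta)\ip{\1_{S_K}-m}\phi+O(|B_K|)$. Thus the maximum is at most $2\delta+o(1)$, which completes the proof of Proposition \ref{prop:density}. \qed

\section{Equidistribution of the cyclic random walk}\label{sec:equi}

\subsection{The setting and main result}

From now on $m>0$. We choose a sequence $K\to\infty$ with $K=o(N)$, and write $\Lambda=\Lambda_K$, so that
\begin{equation}\label{eq:K}
|\Lambda|\to m.
\end{equation}
In the setting of Theorem \ref{thm:main}, any sufficiently slowly growing sequence works, by Theorem \ref{thm:density}. For Theorem \ref{thm:cube} we may assume $r\to\infty$, since bounded $r$ is covered by Theorem \ref{thm:main}. There we take $K=r^{10}$ and verify \eqref{eq:K} in Section \ref{sec:cube}.

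For fixed $K_0$, every slice $\Lambda_t$ is eventually contained in $S_{K_0}$ and has measure $|\Lambda|$. Thus \eqref{eq:K} and Proposition \ref{prop:density} give, for every small family $\cC$,
\begin{equation}\label{eq:Lambda}
\sup_t\max_{\phi\in\cC}|\ip{\1_{\Lambda_t}-m}\phi|\to0.
\end{equation}
Call a finite union of arcs $A\subset\Lambda$ \emph{tame} if $\#\partial A\le N/\sqrt K$.

\begin{proposition}\label{prop:equi}
In the setting of Theorem \ref{thm:main} or Theorem \ref{thm:cube},
\[
\sup_{A\text{ tame}}\big\|P\1_A-|A|\big\|_1\to0.
\]
\end{proposition}

\subsection{Gluing the past to the future}

For $\phi\colon V\to\mathbb C$ with $|\phi|\le1$, define
\[
u_L^+(x)=\frac1L\sum_{i=1}^L\phi(\sigma^ix),\qquad u_L^-(x)=\frac1L\sum_{i=0}^{L-1}\phi(\sigma^{-i}x),\qquad\Delta_L=|u_L^+-u_L^-|.
\]
Extend these functions to $\Omega$ by making them constant on strands. We have $u_L^+=u_L^-\circ\sigma^L$ and $2u_{2L}^+=u_L^++u_L^+\circ\sigma^L$. The parallelogram law gives $\|\Delta_L\|_2^2=4\|u_L^+\|_2^2-4\|u_{2L}^+\|_2^2$, and so
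\begin{equation}\label{eq:telescope}
\sum_{L=1,2,4,\dots}\|\Delta_L\|_2^2\le4.
\end{equation}
Also, for tame $A$,
\begin{equation}\label{eq:slide}
\ip{\1_A}{u_L^\pm}=\ip{\1_{A_0}}\phi+O(L/\sqrt K).
\end{equation}

\begin{lemma}[Gluing]\label{lem:glue}
Let $\omega$ have a tolerant law. Let $\phi$ and $D\subset\Omega$ be functions of $\omega$ and of independent auxiliary randomness. Suppose that inserting a bridge with both ends in $D$ changes $\phi$ at no more than two vertices. Then, for a random adjacent pair,
\[
\E\big[\1\{\xi,\eta\in D,\ (\xi,\eta)\text{ is $L$-free}\}\,|u_L^-(\xi)-u_L^+(\eta)|\big]\le C\big(\E\|\Delta_L\|_2^2\big)^{1/2}+C/L.
\]
\end{lemma}

\begin{proof}
Insert the bridge $\xi\eta$ and consider the strand that jumps from $\xi$ to $\eta$. By freeness, its last $L$ visits to the slice $t=0$ are those of $\xi$ in $\omega$, and its next $L$ visits are those of $\eta$ in $\omega$. Each list consists of distinct vertices. So in $\omega+\xi\eta$ the value of $\Delta_L(\eta)$ is within $8/L$ of the old value of $|u_L^-(\xi)-u_L^+(\eta)|$. By \eqref{eq:mecke}, the left side is at most
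\[
C\,\E\frac1N\sum_{(\xi,\eta)\in\vec\omega}\Delta_L(\eta)+\frac8L=C\,\E\ip{\Delta_L}j+\frac8L.
\]
Apply Cauchy--Schwarz and Lemma \ref{lem:basic}(a).
\end{proof}

Put
\[
\cG_L(\phi)=\|\Delta_L\|_1+\E\big[\1\{\xi,\eta\in\Lambda_L\}\,|u_L^-(\xi)-u_L^+(\eta)|\ \big|\ \omega\big].
\]

\begin{lemma}\label{lem:harmonic}
Uniformly in $\phi$ and $L\le K$, the function $\psi=m^{-1}P(\1_\Lambda u_L^+)$ satisfies
\[
\|\1_\Lambda(u_L^+-\psi)\|_1+\|\psi-P\psi\|_1\le C\cG_L(\phi)+o(1).
\]
\end{lemma}

\begin{proof}
Averaging over $\eta$ gives $\|\1_\Lambda(u_L^-P\1_\Lambda-m\psi)\|_1\le\cG_L(\phi)$. By \eqref{eq:Lambda} for the family $\cP$ and duality, $\|P\1_\Lambda-m\|_1\to0$. Since $\|u_L^+-u_L^-\|_1\le\cG_L(\phi)$, this bounds the first term. For the second, write
\[
m(\psi-P\psi)=P\big(\1_\Lambda(u_L^+-\psi)\big)+P\big((\1_\Lambda-m)\psi\big).
\]
It suffices to bound the last summand for real $\phi$. On the slice $t$, its $L^1$ norm is $\sup_{|f|\le1}\ip{\1_{\Lambda_t}-m}{\psi_t\,Pf}$. Both $m\psi_t$ and $Pf$ are close to elements of $\cP$, and the products of two elements of $\cP$ form a small family. So \eqref{eq:Lambda} applies.
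\end{proof}

In the setting of Theorem \ref{thm:cube}, put $g=1/100$. In both settings let $\Pi$ be the orthogonal projection onto the mean-zero eigenfunctions of $P$ with eigenvalue greater than $1-g$. We will use
\begin{equation}\label{eq:low}
\sup_{A\text{ tame}}\|\Pi\1_A\|_2\to0.
\end{equation}
For Theorem \ref{thm:main} this is trivial, because $\Pi=0$. For Theorem \ref{thm:cube} it is proved in Section \ref{sec:cube}.

\begin{proof}[Proof of Proposition \ref{prop:equi}]
Let $J\to\infty$ so slowly that $4^J=o(\min(d,\sqrt K))$ and $4^J\log\#\cP=o(N)$. For $\phi\in\cP$ set
\[
H_\phi=\frac NJ\sum_{i=J+1}^{2J}\cG_{2^i}(\phi).
\]
By Lemma \ref{lem:glue} with $D=\Omega$, together with \eqref{eq:free} and \eqref{eq:telescope}, we have $\E H_\phi=o(N)$ uniformly over $\phi$ and over all tolerant measures.

An insertion alters $u_L^\pm$ and $\1_{\Lambda_L}$ on $O(L)$ strands only, so it changes $H_\phi$ by $O(4^J)$. Thus $\mu$ tilted by $e^{\varepsilon H_\phi}$ is tolerant for $\varepsilon=c4^{-J}$. Now \eqref{eq:tilt} gives $\E\max_{\phi\in\cP}H_\phi=o(N)$. Consequently every $\phi\in\cP$ has a scale $L\le4^J$ with $\cG_L(\phi)=o(1)$, uniformly in $\phi$.

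Let $\psi$ be as in Lemma \ref{lem:harmonic} at this scale. It is bounded, so $\|\psi-P\psi\|_2=o(1)$. Therefore $\psi$ is within $o(1)$ of the sum of $\Pi\psi$ and its slice-wise mean. Using \eqref{eq:slide}, Lemma \ref{lem:harmonic}, \eqref{eq:low} and $|A_t|=|A|+o(1)$, we get
\[
\ip{\1_{A_0}}\phi=\ip{\1_A}\psi+o(1)=|A|\ip1\psi+o(1),
\]
uniformly in $\phi\in\cP$ and in tame $A$. Moreover $\ip1\psi=m^{-1}\ip{\1_{\Lambda_0}}\phi=\ip1\phi+o(1)$ by \eqref{eq:Lambda}. By Lemma \ref{lem:net} and duality, $\E\sup_A\|P\1_{A_0}-|A|\|_1\to0$. The measure $\mu$ is invariant under rotations of $\T$, so we may replace $A_0$ by $A_t$ and integrate over $t$.
\end{proof}

\subsection{Hamming graphs of growing dimension}\label{sec:cube}

Here $\theta=1$, $\lambda>1$, $G=H(r,n)$ with $r\to\infty$, and $K=r^{10}$. Recall that $N\geq2^r$. It remains to prove \eqref{eq:K} and \eqref{eq:low}.

Let $X$ be uniform on a set $A\subset V$. The chain rule bounds the sum of the entropies of $X_i$, given the other coordinates, by $\log_2\#A$. The $i$-th summand is at least the probability that $X$ has a neighbor in $A$ in direction $i$. Hence
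\begin{equation}\label{eq:iso}
\E\,P\1_A(X)\le r^{-1}\log_2\#A.
\end{equation}
Call a pair \emph{close} if the walk leads from one of its points to the other in time less than $K$. Each slice can be covered by blocks of at most $4K$ points, with every point in at most two blocks, so that every close pair shares a block. By \eqref{eq:iso}, a random adjacent pair is close with probability $O(r^{-1}\log r)=o(1)$.

\begin{proof}[Proof of \eqref{eq:K}]
Call a bridge exceptional if it joins a loop shorter than $K$ to a different loop. Deleting it makes its ends a close pair. By \eqref{eq:mecke}, the expected number of exceptional bridges is $o(N)$.

Let $V'$ be the set of vertices $x$ that carry no exceptional bridge and for which $\{x\}\times\T$ meets a loop shorter than $K$. Then $\{x\}\times\T$ lies in that loop. So the components of the multigraph induced on $V'$ have fewer than $K$ vertices. Every bridge leaving such a component ends at a vertex carrying an exceptional bridge. By Lemma \ref{lem:basic}(a), there are $o(N)$ leaving bridges in total.

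Consider sets of $s<K$ vertices that contain a given vertex, are connected by bridges, and have at most $\delta s$ leaving bridges. The graph $G$ has at most $(ed)^{s-1}$ subtrees with $s$ vertices through a given vertex. By \eqref{eq:iso}, the expected number of such sets is at most
\[
(e\lambda)^{s-1}\,\Pp\big(\mathrm{Poisson}((1-o(1))\lambda s)\le\delta s\big).
\]
Since $\lambda e^{1-\lambda}<1$, this is at most $Ce^{-cs}$ for a suitable fixed $\delta>0$.

Fix $K_0$. A component of $V'$ that lies in $S_{K_0}$ and has fewer than $K_0$ vertices must have a leaving bridge. The components with at least $K_0$ vertices are controlled by the preceding two paragraphs. Thus $\E|V'\cap S_{K_0}|\le Ce^{-cK_0}+o(1)$. The same bound follows for $\E(|S_{K_0}|-|\Lambda|)$. Proposition \ref{prop:density} finishes the proof.
\end{proof}

\begin{proof}[Proof of \eqref{eq:low}]
The characters $\chi_a$, $a\in\mathbb Z_n^r$, are eigenfunctions of $P$. If $a$ has $w$ nonzero coordinates, the eigenvalue is at most $1-w/r$. So the range of $\Pi$ is spanned by at most $\sum_{w\le r/100}\binom rw n^w\le N^{1/10}$ characters, which we call \emph{low}.

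We use the Poincaré inequality for Poisson processes \cite{LP}: the variance of a functional is at most the integral, against the intensity, of the mean square of its change under one insertion. In particular,
\begin{equation}\label{eq:poincare}
\text{a functional that changes by $O(K/N)$ under insertions has variance $O(K^2/N)$.}
\end{equation}

\emph{Step 1: the averages of a character are nearly proportional to it.} Take a low character $\phi=\chi_a$; all estimates are uniform in $a$. By \eqref{eq:telescope} there is a dyadic $L\in[r^2,r^4]$ with $\E\|\Delta_L\|_2^2=o(1)$. Lemma \ref{lem:glue} and the bound on close pairs give $\E\cG_L(\phi)=o(1)$.

By Lemma \ref{lem:harmonic}, $\psi$ is within $o(1)$ of its slice-wise projection onto the constants and the low characters. Each coefficient $\ip{\psi_t}{\chi_b}$ satisfies \eqref{eq:poincare}. By translation invariance its mean vanishes unless $b=a$. As $N^{1/10}K^2/N\to0$, there is a bounded deterministic function $v(t)$ with
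\begin{equation}\label{eq:v}
\E\|\1_\Lambda(u_L^\pm-v\chi_a)\|_1=o(1).
\end{equation}

\emph{Step 2: $v$ is negligible.} Choose $i$ with $a_i\ne0$, and let $(\xi,\eta)$ be a random adjacent pair in direction $i$. By symmetry of the coordinates, it is close with probability $o(1)$. Let $j_i(x)$ count the jumps in direction $i$ on the strand of $x$. The proof of Lemma \ref{lem:glue}, restricted to bridges in direction $i$, gives
\[
\E\big[\1\{(\xi,\eta)\text{ is $K$-free}\}\,|u_L^-(\xi)-u_L^+(\eta)|\big]\le Cr\,\E\ip{\1_\Lambda\Delta_L}{j_i}
\le C\,\E\Big\langle\1_\Lambda\Big(\Delta_L+\frac{4r}L\Big),\sum_{s<r}j_i\circ\sigma^s\Big\rangle.
\]
The second inequality uses $|\Delta_L\circ\sigma-\Delta_L|\le4/L$.

On $\Lambda$, the last sum is at most $2Y$, where $Y$ is the number of distinct bridges in direction $i$ met by time $r$. Deleting a bridge does not affect the walk before it first meets that bridge. The Mecke formula therefore gives $\E Y\le\lambda$ and $\E\binom Y2\le\lambda\E Y$. By Cauchy--Schwarz the displayed expectation is $o(1)$.

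By Harris' inequality for the increasing events $\{x\in S_{K_0}\}$, by transitivity and by \eqref{eq:K}, any two given points of $\Omega$ both lie in $\Lambda$ with probability at least $m^2-o(1)$. Also $\E|\chi_a(\xi)-\chi_a(\eta)|\ge1$. Together with \eqref{eq:v}, this forces $\int|v|\,dt=o(1)$. Hence $\E\|\1_\Lambda u_L^+\|_2^2=o(1)$. This norm is nonincreasing along dyadic scales, so the same holds at the largest dyadic $L_1\le r^4$.

\emph{Step 3: linear combinations.} Write $u^\chi$ for $u^+_{L_1}$ computed from $\chi$. Consider the matrix $\Gamma_{ab}=\ip{\1_\Lambda u^{\chi_a}}{u^{\chi_b}}$, indexed by the low characters. Its mean is diagonal by translation invariance, and has entries $o(1)$ by Step 2. By \eqref{eq:poincare}, the expected squared Hilbert--Schmidt norm of $\Gamma-\E\Gamma$ is $O(N^{1/5}K^2/N)$. So $\|\Gamma\|_{\rm op}\to0$.

For tame $A$ and a unit vector $\chi$ in the range of $\Pi$,
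\[
|\ip{\1_{A_0}}\chi|\le|\ip{\1_{A_0}}{u^\chi}|+C(L_1/\sqrt K)^{1/2}\le\|\Gamma\|_{\rm op}^{1/2}+o(1).
\]
Thus $\sup_A\|\Pi\1_{A_0}\|_2\to0$, and rotation invariance gives \eqref{eq:low}.
\end{proof}

\section{Macroscopic cycles}\label{sec:macro}

The only geometric inputs in this section are \eqref{eq:K} and Proposition \ref{prop:equi}. By Lemma \ref{lem:basic}(a), the variables $W(A,B)$ are bounded in $L^2$, so events of vanishing probability may be discarded.

\subsection{Contacts between long loops}

\begin{lemma}\label{lem:close}
If $\delta_N\to0$, then the probability that a random adjacent pair lies on a loop of $\Lambda$, at distance at most $\delta_NN$ along that loop, tends to zero.
\end{lemma}

\begin{proof}
Fix $\delta>0$. Cut each loop longer than $\delta N$ into arcs with lengths in $[\delta N,2\delta N]$. Group the other loops of $\Lambda$ into $O(1/\delta)$ bundles of measure at most $2\delta$. All these sets are tame. A pair as in the statement lies in one of them, or in two consecutive arcs. By Proposition \ref{prop:equi}, this has probability $O(\delta)+o(1)$.
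\end{proof}

Let $A$ be a finite union of arcs, depending on $\omega$ and on independent randomness. We call $A$ \emph{stable} if it is unchanged by inserting a bridge with both ends outside $A$.

\begin{lemma}\label{lem:contacts}
If $A$ is stable, then, uniformly over tame sets $B,B'\subset\Lambda\setminus A$,
\[
W(A,B)\,|B'|-W(A,B')\,|B|\to0.
\]
\end{lemma}

\begin{proof}
Let $f(x)$ be the number of $(\xi,\eta)\in\vec\omega$ with $\xi\in A$ and $\eta$ on the strand of $x$. Fix $q\ge1$ and put $\phi=\min(f,q)/q$. An insertion outside $A$ affects only two strands, so Lemma \ref{lem:glue} applies with $D=\Omega\setminus A$.

By \eqref{eq:telescope}, we can choose a dyadic $L\to\infty$ with $L=o(\min(d,\sqrt K))$ and $\E\|\Delta_L\|_2^2\to0$. Lemma \ref{lem:glue} and \eqref{eq:free} give
\[
\ip{\1_Bu_L^-}{P\1_{B'}}=\ip{P\1_B}{\1_{B'}u_L^+}+o(1).
\]
By Proposition \ref{prop:equi} and \eqref{eq:slide}, this says that $|B'|\ip{\1_{B_0}}\phi=|B|\ip{\1_{B'_0}}\phi+o(1)$. Finally, since $f\le j$,
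\[
\big|q\ip{\1_{B_0}}\phi-W(A,B)\big|\le\|j\|_2^2/q+\|j\|_2K^{-1/4},
\]
and likewise for $B'$. Let $N\to\infty$ and then $q\to\infty$.
\end{proof}

\subsection{Mesoscopic cycles}

\begin{proposition}\label{prop:meso}
If $\delta=\delta_N\to0$, then the measure $a_*$ of the union of the loops with lengths in $[K,\delta N]$ tends to zero.
\end{proposition}

\begin{proof}
Let $\zeta$ be an independent uniform point of $\Omega$. Let $\gamma$ be its loop, $R$ the length of $\gamma$, and $\cE=\{K\le R\le\delta N\}$. Let $a$ be the total measure of the loops with lengths in $[K,R]$, and $a'$ that of the loops of length at least $R$.

Place Poisson points on $\Omega$ at rate $1/R$ per unit length. We obtain them from a single independent Poisson process on $\Omega\times[0,\infty)$, by keeping the points whose last coordinate is at most $1/R$. Let $A$ be the union of $\gamma$ and of the trajectories of duration $R$ started at these points. Then $A$ is stable.

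On $\cE$, let $B$ be the union of the loops with lengths in $[K,R]$ that are disjoint from $A$, and let $B'=\Lambda\setminus A$. The set $B$ is tame. So is $B'$, outside an event of probability $O(K^{-1/2})$. Given $\omega$ and $\zeta$, each loop other than $\gamma$ with length in $[K,R]$ belongs to $B$ independently, with probability at least $1/e$. The conditional variance of $|B|$ is at most $\delta$. Hence $|B|\ge a/e-o(1)$ on $\cE$.

A bridge counted by $W(A,B)$ joins a loop with length in $[K,\delta N]$ to a different loop. Deleting it produces a pair as in Lemma \ref{lem:close}. By \eqref{eq:mecke}, $\E[\1_\cE W(A,B)]\to0$. Lemma \ref{lem:contacts} now yields
\begin{equation}\label{eq:mesoup}
\E[\1_\cE\,a\,W(A,B')]\to0.
\end{equation}

We next bound this expectation from below. Let $(\xi,\eta)\in\vec\omega$ be $R$-free, with both ends outside $\gamma$. The arcs of length $R$ that precede $\xi$ and $\eta$ are disjoint. So on $\cE$, given $\omega$ and $\zeta$, we have $\xi\in A$ and $\eta\in B'$ with probability $e^{-1}(1-e^{-1})$. Inserting a bridge outside $\gamma$ leaves $R$ unchanged and decreases $a$ by at most $2\delta$. By \eqref{eq:mecke}, the expectation in \eqref{eq:mesoup} is at least
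\[
c\,\E\big[\1_\cE\,a\,\1\{(\xi,\eta)\text{ is $R$-free},\ \xi,\eta\notin\gamma\}\big]-o(1)=c\,\E[\1_\cE\,a\,a'^2]-o(1),
\]
where $(\xi,\eta)$ is now a random adjacent pair. The equality follows from Proposition \ref{prop:equi} and Lemma \ref{lem:close}.

Take four independent uniform points, with loop lengths $R_1,\dots,R_4$. Then
\[
\E[\1_\cE\,a\,a'^2]\ge\Pp(K\le R_1\le R_2\le R_3\le R_4\le\delta N)\ge\E a_*^4/24.
\]
Thus $a_*\to0$.
\end{proof}

\subsection{The sampling formula. Proof of Theorems \ref{thm:main} and \ref{thm:cube}}

For distinct points $z_1,\dots,z_k\in\Omega$, define a permutation $\pi[z_1,\dots,z_k]$ of $\{1,\dots,k\}$ as follows. It maps $i$ to the index of the first of these points that the walk from $z_i$ visits at a positive time. Let $\zeta_1,\zeta_2,\dots$ be independent uniform points of $\Omega$. Pass to a subsequence along which all the limits
\[
p_k(\pi)=\lim\Pp\big(\zeta_1,\dots,\zeta_k\in\Lambda,\ \pi[\zeta_1,\dots,\zeta_k]=\pi\big)
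\]
exist. Each $p_k$ is a class function, that is, it is invariant under conjugation. Write $\cyc\pi$ for the number of cycles of $\pi$.

\begin{lemma}\label{lem:balance}
Let $k\ge2$ and $\tau=(1\,2)$. There is a class function $q$ such that, for all $\pi$,
\[
\theta^{-\cyc\pi}p_k(\pi)=q(\tau\pi).
\]
\end{lemma}

\begin{proof}
Define
\[
q_N(\pi)=\E\,\frac1N\sum_{\substack{(\xi,\eta)\in\vec\omega\\K\text{-free}}}\1\big\{\zeta_3,\dots,\zeta_k\in\Lambda,\ \pi[\xi,\eta,\zeta_3,\dots,\zeta_k]=\pi\big\}.
\]
Inserting a $K$-free bridge $\xi\eta$ preserves $\Lambda$. It turns the permutation $\pi$ of the $k$ points into $\tau\pi$, and it changes $\ell$ by $\cyc(\tau\pi)-\cyc\pi$. So \eqref{eq:mecke} gives
\begin{equation}\label{eq:balance}
q_N(\tau\pi)=\lambda\theta^{\cyc(\tau\pi)-\cyc\pi}\,\Pp\big((\xi,\eta)\text{ is $K$-free},\ \zeta_3,\dots,\zeta_k\in\Lambda,\ \pi[\xi,\eta,\zeta_3,\dots,\zeta_k]=\pi\big).
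\end{equation}
It suffices to show that this probability tends to $p_k(\pi)$, and that the limit of $q_N$ is a class function.

Take further independent uniform points $z_1,\dots,z_M$. Let $I_i$ be the arc from $z_i$ to the next of these points. Each $I_i$ is stable, and it is tame when $z_i\in\Lambda$. Put $x_i=|I_i|\1_{z_i\in\Lambda}$, and let $O$ be the union of the loops in $\Lambda$ that contain no $z_i$.

We write $\epsilon_M$ for any quantity with $\lim_M\limsup_N|\epsilon_M|=0$. Proposition \ref{prop:meso} gives $\E|O|=\epsilon_M$. Two uniform points in the same arc are consecutive among $M+2$ exchangeable points, so $\E\sum_ix_i^2\le2/(M+1)$. Note also that points lying in distinct arcs $I_{i_1},\dots,I_{i_k}$ induce the permutation $\pi[z_{i_1},\dots,z_{i_k}]$.

\emph{The probability in \eqref{eq:balance}.} By Lemma \ref{lem:close} we may replace $K$-freeness by $\xi,\eta\in\Lambda$. By Proposition \ref{prop:equi}, the conditional probability of $\xi\in I_i\cap\Lambda$, $\eta\in I_l\cap\Lambda$ is $x_ix_l+o(1)$, also when $i=l$. Hence both this probability and $p_k(\pi)$ equal
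\[
\E\sum_{i_1,\dots,i_k\text{ distinct}}x_{i_1}\cdots x_{i_k}\1\{\pi[z_{i_1},\dots,z_{i_k}]=\pi\}+\epsilon_M.
\]

\emph{The limit of $q_N$.} The following terms contribute only $\epsilon_M$ to $q_N$.
\begin{itemize}
\item Bridges with an end in $O$, by \eqref{eq:UI}.
\item Bridges with both ends in one arc $I_i$. Deleting such a $K$-free bridge leaves one of its ends in $O$, so \eqref{eq:mecke} bounds their contribution by $C\E|O|$.
\item Terms in which one of $\zeta_3,\dots,\zeta_k$ lies in $O$, or shares an arc with another of the $k$ points. Here we use the bounds on $\E|O|$ and $\E\sum_ix_i^2$, and Cauchy--Schwarz.
\end{itemize}
For $i\neq l$ put $W_{il}=W(I_i\cap\Lambda,I_l\cap\Lambda)$. If a bridge counted here is not $K$-free, then one of the points $z_1,\dots,z_M$ lies within distance $K$ of one of its ends, along a loop. Such bridges contribute $O(MK/N)=o(1)$ in expectation. Therefore
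\begin{equation}\label{eq:q}
q_N(\pi)=\E\sum_{i_1,\dots,i_k\text{ distinct}}W_{i_1i_2}\,x_{i_3}\cdots x_{i_k}\1\{\pi[z_{i_1},\dots,z_{i_k}]=\pi\}+\epsilon_M.
\end{equation}

Fix $M$, and take a subsequential limit in law of $(x_i)$, $(W_{il})$ and $\pi[z_1,\dots,z_M]$. In the limit $W$ is symmetric, and $W_{il}=0$ when $x_l=0$, by \eqref{eq:UI}. Lemma \ref{lem:contacts} gives $W_{il}x_{l'}=W_{il'}x_l$ for $l,l'\ne i$. These relations force $W_{il}=w\,x_ix_l$ for all $i\ne l$, with a single random $w$. The main term of \eqref{eq:q} is then invariant under conjugation of $\pi$, as one sees by permuting the indices $i_1,\dots,i_k$. Letting $M\to\infty$ completes the proof.
\end{proof}

\begin{proof}[Proof of Theorems \ref{thm:main} and \ref{thm:cube}]
If $m=0$, then $c_1/N\to0$ by Theorem \ref{thm:density}. Let $m>0$ and $k\ge2$.

Both $h_k(\pi)=\theta^{-\cyc\pi}p_k(\pi)$ and $q$ are class functions. So Lemma \ref{lem:balance} holds for every transposition in place of $\tau$, with the same $q$. Hence $h_k(\tau'\tau\pi)=q(\tau\pi)=h_k(\pi)$ for all transpositions $\tau,\tau'$. It follows that
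\[
h_k=a_k+b_k\operatorname{sgn},\qquad|b_k|\le a_k,\quad a_k>0.
\]
A permutation of $k$ points has $k+1$ extensions to one more point. One of them adds a fixed point. The other $k$ keep the number of cycles and reverse the sign. Since $|\Lambda|\to m$, summing $p_{k+1}$ over these extensions gives $mp_k$. Thus
\[
ma_k=(\theta+k)a_{k+1},\qquad mb_k=(\theta-k)b_{k+1}.
\]
Consequently $|b_k|/a_k\le\prod_{i\ge k}|\theta-i|/(\theta+i)=0$. As $\sum_\pi p_k(\pi)=m^k$, we conclude that
\[
p_k(\pi)=\frac{m^k\,\theta^{\cyc\pi}}{\theta(\theta+1)\cdots(\theta+k-1)}.
\]

Apart from the factor $m^k$, this is the Ewens law. The cycles of an Ewens permutation are distributed as the partition induced by $k$ independent samples from $\PD(\theta)$; see \cite{Pit}.

A product of power sums $\sum_i(c_i/N)^s$, $s\ge2$, is the conditional probability that prescribed groups of the points $\zeta_i$ each lie on a single loop. Loops outside $\Lambda$ contribute $O(K/N)$ to it. So all joint moments of these power sums converge to those of $m\cdot\PD(\theta)$. The power sums are continuous and separate points on the compact space $\{x_1\ge x_2\ge\dots\ge0,\ \sum x_i\le1\}$ with the product topology. This proves \eqref{eq:PD} along the subsequence, and hence along the whole sequence.
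\end{proof}

\appendix
\section{Appendix -- Proofs of Lemmas \ref{lem:basic} and \ref{lem:net}}\label{app}

\begin{proof}[Proof of Lemma \ref{lem:basic}]
By iterating \eqref{eq:mecke}, the expected number of $s$-tuples of distinct bridges in a given set is at most $C^s$ times its value under $\mathcal B$. If $\deg(x)\ge s$, there are $s$ bridges at $x$. If $j(x)\ge s$, there is a path of $s$ bridges from $x$ with increasing times. Both events therefore have probability at most $C^s/s!$, which proves (a).

For (b), suppose that the bridges crossed by a loop form a forest. A closed walk in a forest crosses each of its edges in both directions. So a loop that contains the segment of $\{x\}\times\T$ just below a bridge also contains the segment just above it. It therefore contains all of $\{x\}\times\T$, and it equals $D\times\T$ for a tree cluster $D$.

Hence, if $(x,0)\in B_K$, then for any $R$ one of two things happens. Either the walk from $(x,0)$ makes more than $R$ jumps by time $K$, or the ball of radius $R$ around $x$ in the multigraph contains a cycle. The expected fraction of vertices of the first kind is at most $CK/R$, since $\sigma$ is a bijection and $\E j(x)\le C$. The second event requires a tree of at most $2R$ bridges containing $x$, and one more bridge between two of its vertices. This has probability $O_R(1/d)$. Let $N\to\infty$ and then $R\to\infty$.
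\end{proof}

\begin{proof}[Proof of Lemma \ref{lem:net}]
Put $\delta=d^{-1/4}$. Since $\operatorname{tr}P^2=N/d$, at most $N/\sqrt d$ eigenvalues of $P$ exceed $\delta$ in absolute value. Every $Pf$ lies within $\delta$ of the unit ball in the span of the corresponding eigenvectors. That ball has a $\delta$-net with at most $(3/\delta)^{N/\sqrt d}=e^{o(N)}$ elements. Truncate these elements to $[-1,1]$ and add the constant $1$.
\end{proof}

\end{document}
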